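\documentclass[12pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{theoremA}{Theorem A}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\TT{\mathbb T}
\def\Qpb{\overline{\Q}_p}
\def\cM{\mathcal M}
\def\cO{\mathcal O}
\def\cD{\mathcal D}
\def\cK{\mathcal K}
\def\cS{\mathcal S}
\def\m{\mathfrak m}
\def\fq{\mathfrak q}
\def\fr{\mathfrak r}
\def\be{\mathbf e}
\def\bc{\mathbf c}
\def\Wt{\widetilde W}
\def\hB{\widehat B}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
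\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\numberwithin{equation}{section}

\begin{document}

\title[Shimura correspondence for level $p^\infty$]
{Shimura correspondence for level $p^\infty$ and the central values of $L$-series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pacetti and Tornar\'\i a proved a Gross formula for newforms of weight $2$ and level $p^2$ and for discriminants divisible by $p$. Most of these newforms are supercuspidal at $p$, so they belong to no Hida or Coleman family.

We show that, for $p\ge5$, the Fourier coefficients in their formula are specializations of the coefficients of a ternary theta series defined over the whole $p$-adic Hecke algebra. This series gives a Gross formula in all even weights and all levels $Np^n$ at once, with no hypothesis on the slope or on the residual representation. At the forms of weight $2$ with the opposite sign, which include those that do not transfer to the definite quaternion algebra, its coefficients are $p$-adic logarithms of Heegner points. As an application, we deduce the non-vanishing of central values in all weights and levels from a single computation modulo $p$.
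\end{abstract}

\maketitle

\section*{Introduction}

By a theorem of Waldspurger \cite{Wa81}, the central values of the quadratic twists of a newform $f$ are essentially the squares of the Fourier coefficients of a form of half-integral weight. For weight $2$ and prime level, Gross \cite{Gr} built this form from the ternary lattices of a definite quaternion algebra, and square-free levels were treated in \cite{BSP}. Pacetti and Tornar\'\i a \cite[Theorem A]{PT} considered level $p^2$ and fundamental discriminants $D=-pd<0$. They proved that
\begin{equation}\label{eq:PT}
L(f,1)\,L(f,D,1)=4\pi^2\,\frac{\ip{f,f}}{\ip{e_f,e_f}}\,\frac{c_d^2}{\sqrt{pd}},
\end{equation}
where $L(f,D,s)=\sum a(m)\left(\frac Dm\right)m^{-s}$. Here $e_f$ is an eigenvector on the ideal classes of an order of discriminant $p^2$, fixed by an involution $W_{\mathfrak p}$ which depends on $\left(\frac dp\right)$, and $\sum c_dq^d$ is its theta series. Explicit formulas for one form at a time have since been obtained in much greater generality \cite{CST,ST}.

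We study how \eqref{eq:PT} varies with $f$. The Shimura correspondence was interpolated along ordinary families by Hida \cite{Hi} and Stevens \cite{St}, and along the eigencurve by Ramsey \cite{Ra}. These theories need a non-zero eigenvalue of $U_p$, so they see no form that is supercuspidal at $p$. Every newform does define a point of the big Hecke algebra $\TT$, which for trivial character has two $p$-adic parameters. Modular symbols and Kato's classes have been interpolated over such algebras \cite{CW}. Our purpose is to do this for the square roots $c_d$, and to see what they become when $f$ does not satisfy the hypothesis of \eqref{eq:PT}.

Fix a prime $p\ge5$, an integer $N\ge1$ prime to $p$, an isomorphism $\Qpb\simeq\C$, and an integer $\delta<0$ exactly divisible by $p$. Call $d$ \emph{admissible} if $D=-pd<0$ is a fundamental discriminant, $D/\delta$ is a square in $\Z_p^\times$, and every prime factor of $N$ splits in $K=\Q(\sqrt D)$. A \emph{newform} will be a normalized cuspidal newform $f=\sum a(m)q^m$ of weight $2k\ge2$, level $Np^n$ with $n\ge0$, and trivial character. It gives a homomorphism
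\[
\lambda_f:\TT\to\Qpb,\qquad T_\ell\mapsto a(\ell)/\ell^{k-1}\quad(\ell\nmid Np).
\]
Let $\epsilon(f)$ and $\epsilon'(f)$ be the root numbers of $f$ and $f\otimes\chi_D$; the second is the same for all admissible $d$. Let $w(f)$ be the eigenvalue of the Atkin--Lehner involution $W_N$. Put $f^\circ=\sum_{p\nmid m}a(m)q^m$ and $n^\circ=\max(n,2)$, so that $f^\circ=f$ when $n\ge2$. The Petersson norm $\ip{f^\circ,f^\circ}$ is the unnormalized integral for $\Gamma_0(Np^{n^\circ})$.

In Section~\ref{sec:quat} we replace the finite set of ideal classes by a compact $p$-adic surface $X/T$, where $T$ is a ramified torus containing $W_{\mathfrak p}$. The surface carries Hecke operators and an involution $\Wt$, and every continuous function $e$ on it has a ternary theta series $\Theta(e)$. In Section~\ref{sec:multone} we extend the multiplicity one theorem of \cite{PT} to all continuous eigenfunctions. In Section~\ref{sec:values} we construct eigenfunctions in two ways and evaluate them on special points. Section~\ref{sec:main} puts these results together.

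The technical part is in the appendix. There we use the Casimir operator to prove that the measures on $X/T$ form a finite $\TT$-module. We also prove a form of elliptic regularity for this operator, which allows us to compare $X/T$ with modular curves by means of Eichler's mass formula.

\begin{theoremA}[Main Theorem]
There are continuous Hecke eigenfunctions $\be^\pm:X/T\to\TT$ with $\Wt\be^\pm=\pm\be^\pm$, whose theta series $\Theta(\be^\pm)=\sum\bc_d^\pm q^d\in\TT[[q]]$ have the following properties. For a newform $f$, put $e_f=\lambda_f\circ\be^{w(f)}$ and $c_d(f)=\lambda_f(\bc_d^{w(f)})$.
\begin{enumerate}
\item The function $e_f$ is non-zero. It spans the space of continuous $\lambda_f$-eigenfunctions on $X/T$ on which $\Wt$ acts by $w(f)$.
\item If $\epsilon(f)=\epsilon'(f)=1$, then $e_f$ is classical, and for all admissible $d$
\[
L(f^\circ,k)\,L(f,D,k)=\frac{(4\pi)^{2k}}{4\,(2k-1)!\,p^{\,n^\circ-2}}\,
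\frac{\ip{f^\circ,f^\circ}}{\ip{e_f,e_f}}\,\frac{c_d(f)^2}{\sqrt{pd}}.
\]
\item If $k=1$ and $\epsilon(f)\epsilon'(f)=-1$, there is $\gamma_f\in\C_p^\times$ such that
\[
c_d(f)=\gamma_f\log_f(y_d)
\]
for all admissible $d$, where $y_d$ is the Heegner divisor of \S\ref{sec:heegner}. If moreover $f$ has rational coefficients and $\epsilon(f)=-1$, there is $C_f\in\C^\times$ such that for all admissible $d$
\[
L'(f,1)\,L(f,D,1)=C_f\,\frac{c_d(f)^2}{\sqrt{pd}}.
\]
\end{enumerate}
\end{theoremA}

For $N=k=1$ and $n=2$, part (2) is \eqref{eq:PT} in every case where its two sides do not vanish for reasons of sign. (There are no newforms of weight $2$ and level $9$.) Part (3) covers exactly the newforms of level $p^2$ for which the eigenvector required in \cite{PT} does not exist, such as the non-quadratic twists of forms of level $p$. We do not identify $c_d(f)$ when $\epsilon(f)=\epsilon'(f)=-1$, nor when $k>1$ and $\epsilon(f)\epsilon'(f)=-1$.

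For a single $f$, the identity in (2) is a case of Waldspurger's period formula, and could also be extracted from \cite{CST}. What Theorem~A adds is that the numbers in (2) and (3), for all $f$, are values of the same elements of $\TT$. Thus every congruence between $\lambda_f$ and $\lambda_g$ with $w(f)=w(g)$ passes to $c_d(f)$ and $c_d(g)$, whatever the weights and the powers of $p$ in the levels. For example, let $N=1$ and suppose that $a(\ell)\equiv\ell^{k-1}+\ell^k$ modulo the prime above $p$, for all $\ell\neq p$. If $\epsilon(f)=\epsilon'(f)=1$ and $p$ does not divide the class number of $K$, then $L(f,k)L(f,D,k)\ne0$ (Corollary~\ref{cor:nonvanishing}).

The idea of bounding Hecke eigenspaces through the symbol of the Casimir operator comes from Dospinescu, Pa\v sk\=unas and Schraen \cite{DPS1,DPS2} and from Sorgdrager \cite{So}; ramified tori are used in this context by Zhao \cite{Zh}. For generic residual representations, finer information modulo $p$ is given in \cite{HW,DLH}. Part (3) is modelled on the formula of Bertolini, Darmon and Prasanna \cite{BDP}, where a character of $K$ varies. For versions at primes which do not split see \cite{AI,BKNO}, and for logarithms of points as Fourier coefficients in Hida families see \cite{DT}.

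\section{Quaternion algebras, measures and special points}\label{sec:quat}

Let $B$ be the quaternion algebra ramified at $p$ and $\infty$, and $B^0$ its subspace of trace zero. Let $O$ be an Eichler order of level $N$. For $\ell\ne p$ we identify $O_\ell$ with the matrices over $\Z_\ell$ which are upper triangular modulo $N$. Put $U^p=\prod_{\ell\ne p}O_\ell^\times$ and
\[
X=B^\times\backslash\hB^\times/\widehat\Q^\times U^p .
\]
The compact group $G=B_p^\times/\Q_p^\times$ acts on $X$ on the right. Choose $\xi,j\in B_p$ with
\begin{equation}\label{eq:basis}
\xi^2=\delta,\qquad j^2=u\in\Z_p^\times,\qquad j\xi=-\xi j .
\end{equation}
Let $H\subset G$ be the image of $\exp(\Z_p\xi+\Z_pj\xi+\Z_ppj)$. It is a torsion-free pro-$p$ group, so it acts freely on $X$. By the mass formula the number of orbits is
\[
h=\frac{(p^2-1)\,\psi(N)}{12},\qquad\psi(N)=[\mathrm{SL}_2(\Z):\Gamma_0(N)].
\]
The torus $T=\Q_p(\xi)^\times/\Q_p^\times$ is the product of $\{1,\xi\}$ and the group $T_1\simeq\Z_p$ generated by $\exp\xi$. We write $\Wt$ for translation by $j$, which normalizes $T$. When $N=1$, the set $X/H$ is the set of ideal classes of \cite{PT}, the group $G/H$ is their dihedral group of bilateral ideals, and $\xi$ and $j$ induce their operators $W_{\mathfrak p}$ and $\Wt$.

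The module of measures $M=\Z_p[[X]]$ is free of rank $h$ over $\Lambda=\Z_p[[H]]$. Put $t=[\exp\xi]-1\in\Lambda$ and
\[
\cM=M/tM=\Z_p[[X/T_1]]=\bigoplus_\chi\cM^\chi,
\]
where $\chi$ runs over the four characters of the group generated by $\xi$ and $j$. We write $\cM^\pm$ for $\cM^\chi$ when $\chi(\xi)=1$ and $\chi(j)=\pm1$. Then $\Z_p[[X/T]]=\cM^+\oplus\cM^-$.

\subsection{Classical functions}\label{sec:classical}
Let $V_k$ be the space of harmonic polynomials of degree $k-1$ on $B^0\otimes\Qpb$. A function $e$ on $X/T$ is \emph{classical of weight $2k$} if
\[
e(x)=P_x(x_p\,\xi\,x_p^{-1}),
\]
where $x\mapsto P_x$ is a locally constant map $\hB^\times/\widehat\Q^\times U^pT\to V_k$ with $P_{\gamma x}(y)=P_x(\gamma^{-1}y\gamma)$ for $\gamma\in B^\times$. Choose $\xi_\infty\in B_\infty$ with $\xi_\infty^2=\delta$. Then
\[
\varphi(x,g_\infty)=P_x(g_\infty\,\xi_\infty\,g_\infty^{-1})
\]
is a complex automorphic form. We set $\ip{e,e}=h\int\varphi^2$, for the invariant measure of mass one. If $e$ is a function on $X/H$, this is the height pairing $\sum_xe(x)^2$.

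\subsection{Modular curves and the Hecke algebra}\label{sec:curves}
The relations \eqref{eq:basis}, with $u=1$, are satisfied by the matrices $\xi=\left(\begin{smallmatrix}0&1\\\delta&0\end{smallmatrix}\right)$ and $j=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$. We use the same letters $H,T,T_1,\Lambda,t$ for the objects they define. Now $H$ is the pro-$p$ Iwahori subgroup of $\PGL_2(\Q_p)$.

Let $M'$ be the completed first homology of the tower of open modular curves for $\PGL_2$ with tame level $U^p$, and put $\cM'=M'/tM'$. The curve of level $HU^p$ has Euler characteristic $-(p^2-1)\psi(N)/6=-2h$. Retracting it to a graph with $a_0$ vertices and $a_1$ edges, we get an exact sequence
\begin{equation}\label{eq:complex}
0\to M'\to\Lambda^{a_1}\xrightarrow{\ \partial\ }\Lambda^{a_0}\to\Z_p^2\to0,\qquad a_1-a_0=2h .
\end{equation}
The last term counts connected components, and $H$ acts trivially on it.

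Let $\TT$ be the closed algebra generated by the $T_\ell$, $\ell\nmid Np$, acting on $M\oplus M'$. The locally $V_k$-algebraic vectors in the continuous duals of $M$ and $M'$ come from modular forms of weight $2k$, and $\TT$ acts semisimply on them; for $M'$ see \cite[Theorem 7.4.2]{Em}. We call the resulting points of $\Spec\TT$ \emph{classical}. They include the $\lambda_f$. A classical point $x$ is \emph{supercuspidal} if its automorphic representation $\pi$ is supercuspidal at $p$, and we then put $\mu(x)=\dim(\pi^{p\infty})^{U^p}$.

The following density statement is a variant of those in \cite{EP,Ho}.

\begin{lemma}\label{lem:density}
Fix $\chi$. An element of $\TT$ is zero if it vanishes at all the supercuspidal points $x$ where the fibre of $\cM^\chi$ has dimension at least $\mu(x)$. In particular $\TT$ is reduced and acts faithfully on $\cM^\chi$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be $G$ or $\PGL_2(\Z_p)$, viewed inside $\PGL_2(\Qpb)$. Choose $Y,Z\in\C_p$ algebraically independent over $\Q_p$, and put
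\[
\phi\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)=(aYZ+bY+cZ+d)^2/(ad-bc).
\]
Then $\phi$ has no zeros, $\phi^2$ is injective on $\Gamma$, and $\phi^{k-1}$ is a matrix coefficient of $V_k$. By the Stone--Weierstrass theorem the polynomials in $\phi^2$ are dense in $C(\Gamma,\C_p)$. Hence, for any irreducible smooth representation $\varrho$ of $\Gamma$, the matrix coefficients of the $\varrho\otimes V_k$ with $k$ of a given parity span a dense subspace. Since $M$, respectively $M'$, embeds in a free $\Z_p[[\Gamma]]$-module, it is killed by any element of $\TT$ which kills the vectors of these types in its dual.

For $\Gamma=G$, let $\varrho$ be an irreducible two-dimensional representation of $G/H$. On it $\xi$ has both eigenvalues and $j$ is a scalar, while $j$ acts on the line $V_k^T$ by $(-1)^{k-1}$. So for $k$ of one parity, $\varrho\otimes V_k$ has a $T_1$-fixed vector of character $\chi$. The points of these types are therefore among those in the statement, and our element kills $M$. By the Jacquet--Langlands correspondence it then vanishes at every supercuspidal point. Taking for $\varrho$ a cuspidal representation of $\PGL_2(\F_p)$, we see that it kills $M'$.
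\end{proof}

It follows in the usual way that $\TT$ carries a two-dimensional pseudocharacter of the Galois group $G_{\Q,Np}$, with cyclotomic determinant, and that $\TT$ is a finite product of complete noetherian local rings $\TT_\m$.

\subsection{Theta series and special points}
Choose a half-system of units modulo each prime $\ell\mid Np$ (modulo $4$ if $\ell=2$). Let $\cS$ be the set of $y\in\widehat\Z+2\widehat O$ of trace zero such that
\begin{itemize}
\item for $\ell\mid N$, the upper left entry of $y_\ell$ lies in the half-system;
\item $y_p=\nu\,g\xi g^{-1}$, with $g\in G$ and with $\nu\in\Z_p^\times$ in the half-system.
\end{itemize}
This set is compact, open, and stable under conjugation by $\widehat O^\times$. Both $\nu$ and $g=g(y)\in G/T$ are determined by $y$. For a continuous function $e$ on $X/T$ define
\[
\Theta(e)=\sum_{x\in B^\times\backslash\hB^\times/\widehat O^\times}\frac1{w_x}
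\sum_{\substack{y\in B^0\\x^{-1}yx\in\cS}}e\bigl(x\,g(x^{-1}yx)\bigr)\,q^{-y^2/p}=\sum_dc_d(e)\,q^d,
\]
where $2w_x$ is the order of $B^\times\cap x\widehat O^\times x^{-1}$.

If $e$ is locally constant, $\Theta(e)$ is a linear combination of theta series of cosets of ternary lattices, so it has weight $3/2$. This applies to a $\TT$-valued function modulo any open ideal. If $e$ is classical of weight $2k$, then $\nu^{k-1}e(xg)=P_{xg}(y)$. Hence $\sum\nu_d^{k-1}c_d(e)q^d$ is a modular form of weight $k+1/2$, where $\nu_d$ is the square root of $-pd/\delta$ in the half-system.

\begin{lemma}\label{lem:special}
Let $d$ be admissible, and embed $K$ in $B$. There is $x_d\in\hB^\times$ with $x_d^{-1}\sqrt D\,x_d\in\cS$ and $x_{d,p}^{-1}\sqrt D\,x_{d,p}=\nu_d\xi$. The divisor
\[
z_d=\sum_{a\in\mathrm{Cl}(K)}[a\,x_d]
\]
on $X/T$ satisfies $c_d(e)=e(z_d)$ for all $e$, and it is fixed by $\Wt W_N$.
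\end{lemma}

\begin{proof}
The pairs $(x,y)$ which contribute to $c_d(e)$ are the embeddings of $\cO_K$ in the orders $B\cap x\widehat Ox^{-1}$ with prescribed orientations at the primes dividing $N$. Modulo $B^\times$ they form a torsor under $\mathrm{Cl}(K)$ (see \cite[\S1]{PT}), and their stabilizers are trivial because $\cO_K^\times=\{\pm1\}$. We take $x_d=xg$ for one such pair with $y=\sqrt D$. If $\gamma\in B^\times$ anticommutes with $\sqrt D$, then $\gamma x_djW_N$ has the same properties as $x_d$. This gives the last assertion.
\end{proof}

When $N=1$ and $e$ is a function on $X/H$ fixed by $\xi$ and $j$, the number $e(z_d)$ is the coefficient $c_d$ of \eqref{eq:PT}; see \cite[\S4]{PT}.

\section{Multiplicity one}\label{sec:multone}

For a minimal prime $\fq$ of $\TT$, we write $\rk_\fq$ for the rank of a module at $\fq$. Let $\mu(\fq)$ be the least value of $\mu(x)$ at the supercuspidal points of the component $V(\fq)$. We use two results from the appendix.
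\begin{itemize}
\item Theorem~\ref{thm:finite}: the $\TT$-modules $\cM$ and $\cM'$ are finitely generated, $\TT$ has pure dimension $3$, and $\cM$ is maximal Cohen--Macaulay.
\item Theorem~\ref{thm:compare}: if $2\rk_\fq\cM\ge\rk_\fq\cM'$ for all $\fq$, then equality holds for all $\fq$.
\end{itemize}

\begin{lemma}\label{lem:upper}
We have $\rk_\fq\cM'\le8\mu(\fq)$.
\end{lemma}

\begin{proof}
The module $M'$ is finite over $\TT[[t]]$ and has no $t$-torsion. Since $\TT$ is reduced, the localization of $\TT[[t]]$ at $(\fq,t)$ is a discrete valuation ring. So $\rk_\fq\cM'$ is the rank of $M'$ at $\fq[[t]]$. Choose a supercuspidal point $x:\TT\to\cO_L$ of $V(\fq)$ with $\mu(x)=\mu(\fq)$, where $L/\Q_p$ is finite and large. By semicontinuity, it is enough to bound the rank of $M'\otimes_{\TT,x}\cO_L$ over $\cO_L[[t]]$.

Up to torsion, this module is dual to the $x$-eigenspace in completed cohomology. The Galois representation of $x$ is absolutely irreducible at $p$. By local-global compatibility \cite[\S6.3]{Pan}, \cite[\S7]{PaT}, which needs no residual hypothesis, the eigenspace is $\Pi^{\oplus r}$ for an absolutely irreducible admissible unitary Banach representation $\Pi$ of $\GL_2(\Q_p)$. Its locally algebraic vectors have length $2\mu(x)$, so $r\le2\mu(x)$. It remains to show that the dual of the reduction of $\Pi$ has rank at most $4$ over $\F_L[[t]]$.

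By \cite[Theorem 1.1]{Pas}, either this reduction is supersingular, or its semisimplification is contained in that of a sum of two principal series. The dual of a principal series has rank $[T:T_1]=2$, because $T$ acts simply transitively on $\mathbb P^1(\Q_p)$. In a supersingular representation, the vectors fixed by $H^{p^m}$ form a space of dimension $4p^m+O(1)$ \cite{Mo}. So its dual has rank at most $4$, by Proposition~\ref{prop:small} and Lemma~\ref{lem:small}(1).
\end{proof}

\begin{theorem}\label{thm:multone}
We have $\rk_\fq\cM^\chi=\mu(\fq)$ for all $\chi$ and $\fq$. For every newform $f$, the localization of $\cM^\chi$ at $\ker\lambda_f$ is free of rank one.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:density}, the fibre of $\cM^\chi$ has dimension at least $\mu(\fq)$ on a dense subset of $V(\fq)$. Hence $\rk_\fq\cM^\chi\ge\mu(\fq)$, and
\[
2\rk_\fq\cM\ge8\mu(\fq)\ge\rk_\fq\cM' .
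\]
Theorem~\ref{thm:compare} forces equality, which proves the first assertion.

The local ring of $\TT$ at $\ker\lambda_f$ has dimension $2$. We show that it is regular. Since the Galois representation $\rho$ of $f$ is irreducible, the tangent space embeds in $H^1(G_{\Q,Np},\ad^0\rho)$. The local components of $f$ are generic, so $H^0(\Q_v,\ad^0\rho(1))=0$ for $v\mid Np$. Therefore $H^1(\Q_v,\ad^0\rho)/H^1_f$ is zero for $v\mid N$ and has dimension $2$ for $v=p$. It is thus enough to know that $H^1_f(\Q,\ad^0\rho)=0$. If $f$ has no complex multiplication, this is proved in \cite{NT}. Otherwise $\ad^0\rho$ is the sum of a quadratic character and a non-central critical twist of the representation of a newform of weight $4k-1$. The vanishing then follows from the finiteness of the class group and \cite[Theorem 14.2]{Ka}.

So $\lambda_f$ lies on a single component $V(\fq)$, and the maximal Cohen--Macaulay module $\cM^\chi$ is free there, of rank $\mu(\fq)$. All cusp forms on a component have the same conductor away from $p$ \cite{Sa}. Here that conductor is $N$, so $\mu(\fq)=1$.
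\end{proof}

\section{Special points and central values of $L$-series}\label{sec:values}

Let $f$ be a newform, with automorphic representation $\pi$, and let $d$ be admissible. The sign $\epsilon(\pi_v)\epsilon(\pi_v\otimes\chi_D)\chi_{D,v}(-1)$ is $-1$ at $\infty$ and $1$ at all primes $\ell\neq p$. So at $p$ it equals $-\epsilon(f)\epsilon'(f)$. By Tunnell's theorem \cite{Tu}, if $\epsilon(f)\epsilon'(f)=1$ then $\pi_p$ transfers to $G$ and the transfer has a unique $T$-fixed line. If $\epsilon(f)\epsilon'(f)=-1$, then $\pi_p$ itself has a unique $T$-fixed line.

\subsection{Classical eigenfunctions}

\begin{proposition}\label{prop:gross}
Suppose that $\epsilon(f)\epsilon'(f)=1$. There is a non-zero classical $\lambda_f$-eigenfunction $e$ on $X/T$. It satisfies $\Wt e=\epsilon(f)w(f)e$ and $\ip{e,e}\ne0$, and the identity of Theorem~A(2) holds with $e$ and $c_d(e)$.
\end{proposition}

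\begin{proof}
The transfer of $\pi$ to $B$ has a unique line fixed by $U^p$, $T$ and $\mathbb R(\xi_\infty)^\times$. A generator $\varphi$ gives $e$ as in \S\ref{sec:classical}. The line is stable under complex conjugation, so we may take $\varphi$ real, and then $\ip{e,e}>0$. By \cite[Theorem 4]{Pr}, $j$ acts on the local $T$-fixed line by $-\epsilon(\pi_p)$. Since $j\xi j^{-1}=-\xi$, it acts on $e$ by $(-1)^k\epsilon(\pi_p)=\epsilon(f)w(f)$.

Choose $g_\infty$ which conjugates $\xi_\infty$ into $K_\infty$, and let $\varphi'$ be the translate of $\varphi$ by $(x_d,g_\infty)$. It is fixed by $\widehat\cO_K^\times K_p^\times K_\infty^\times$. Its mean value on the id\`ele classes of $K$ is $\pm e(z_d)/h_D$, where $h_D$ is the class number. Waldspurger's formula \cite{Wa85}, \cite[Theorem 1.4]{YZZ} reads
\[
\frac{c_d(e)^2}{h_D^2}\cdot\frac h{\ip{e,e}}=\frac14\prod_v\alpha_v,\qquad
\alpha_v=\int_{K_v^\times/\Q_v^\times}\frac{(a\varphi'_v,\varphi'_v)}{(\varphi'_v,\varphi'_v)}\,da .
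\]
Here the product of the measures is the Tamagawa measure, of mass $2$, and the Euler product is defined by analytic continuation.

At $p$ and $\infty$, $\alpha_v$ is the volume of $K_v^\times/\Q_v^\times$. For $\ell\ne p$ we have
\[
\alpha_\ell=\mathrm{vol}(\cO_{K,\ell}^\times/\Z_\ell^\times)\,
\frac{L_\ell(f,k)L_\ell(f,D,k)}{L_\ell(\chi_D,1)\,R_\ell},\qquad
R_\ell=\Bigl(1-\frac1\ell\Bigr)\sum_{i\ge0}\frac{a(\ell^i)^2}{\ell^{2ki}} .
\]
For $\ell$ split, which includes $\ell\mid N$, this is read off from the Kirillov model of the new vector. For $\ell$ inert, both sides equal the volume. For $\ell$ ramified, both equal the volume times $1+a(\ell)\ell^{1-k}/(\ell+1)$.

The product of all these volumes is $4/h_D$, because $\cO_{K,p}^\times/\Z_p^\times$ has index $2$ in $K_p^\times/\Q_p^\times$. Also $L(\chi_D,1)=\pi h_D/\sqrt{pd}$. By Rankin's method,
\[
\Bigl(1-\frac1p\Bigr)\prod_{\ell\ne p}R_\ell
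=\operatorname*{Res}_{s=2k}\sum_{p\nmid m}\frac{a(m)^2}{m^s}
=\frac{(4\pi)^{2k}}{(2k-1)!}\cdot\frac{3\ip{f^\circ,f^\circ}}{\pi\,\psi(Np^{n^\circ})} .
\]
Substituting these values and $h=(p^2-1)\psi(N)/12$ gives the formula.
\end{proof}

\subsection{Heegner points}\label{sec:heegner}
Suppose now that $k=1$ and $\epsilon(f)\epsilon'(f)=-1$. A non-zero vector of $\pi$ fixed by $TU^p$ gives a holomorphic differential $\omega$ on the tower of modular curves over $\C_p$. Let $\log_f(y)$ be the $p$-adic abelian integral of $\omega$ from a cusp to $y$, inside the connected component of $y$. By the Manin--Drinfeld theorem it does not depend on the cusp. So $\log_f$ is a locally analytic function, invariant under $TU^p$ and the centre, with the same eigenvalues as $f$ for the $T_\ell$ and $W_N$.

Fix a supersingular elliptic curve over $\overline\F_p$ with endomorphism algebra $B$. Let $\mathcal L$ be the Lubin--Tate tower of deformations of its formal group up to isogeny. By the Serre--Tate theorem, $B^\times\backslash(\mathcal L\times\GL_2(\mathbb A^{p\infty}))$ is the supersingular part of the tower of modular curves. The lift of the formal group with multiplication by $\Z_p[\xi]$, with a suitable basis of its Tate module, is a point $m_0$ of $\mathcal L$. The elements of $\Q_p(\xi)^\times\subset B_p^\times$ act on $m_0$ as elements of $\Q_p(\xi)^\times\subset\GL_2(\Q_p)$. Therefore
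\[
F(x)=\log_f\,[x_pm_0,\,x^p]
\]
is a continuous $\lambda_f$-eigenfunction on $X/T$.

Since $x_{d,p}^{-1}K_px_{d,p}=\Q_p(\xi)$, the points $[x_pm_0,x^p]$ with $x\in\widehat K^\times x_d$ have complex multiplication by $K$. Let $y_d$ be the image of $z_d$ on the modular curve whose level is the stabilizer of $\omega$. It is the trace from the Hilbert class field to $K$ of a Heegner point, and $F(z_d)=\log_f(y_d)$.

\begin{proposition}\label{prop:heegner}
The function $e=F+w(f)\Wt F$ is non-zero, and $c_d(e)=2\log_f(y_d)$ for all admissible $d$.
\end{proposition}

\begin{proof}
The second assertion follows from Lemma~\ref{lem:special}, since $W_NF=w(f)F$.

At each finite level, the period map $\mathcal L\to\mathbb P^1$ is \'etale and $B_p^\times$-equivariant \cite{GH}. It sends $m_0$ to a fixed point $\zeta_0$ of $T$, and the other fixed point is $\zeta_1=j\zeta_0$. So for each $x$ there is a function $F_x$, analytic near $\zeta_0$, such that $F(xg)=F_x(g\zeta_0)$ for $g\in G$ near $1$. The group $\GL_2(\mathbb A^{p\infty})$ permutes the connected components transitively at each finite level at $p$. We can therefore choose $x$ mapping to a component on which $\omega\ne0$, and then $F_x$ is not constant.

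If $e=0$, then for $g$ near $1$
\[
F_x(g\zeta_0)=-w(f)\,F_{xj}(j^{-1}g\zeta_1).
\]
Apply the left invariant derivation given by an element of $B_p^0\otimes\C_p$ whose vector field on $\mathbb P^1$ vanishes at $\zeta_1$ and not at $\zeta_0$. It kills the right side, so $F_x'(g\zeta_0)=0$ for all $g$ near $1$. These points accumulate at $\zeta_0$. Hence $F_x$ is constant, a contradiction.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

\begin{proof}[Proof of Theorem A]
A continuous Hecke eigenfunction $X/T\to\TT$ of sign $\pm$ is the same as an element of the compact group $\Hom_\TT(\cM^\pm,\TT)$. For a newform $f$, the elements $\be$ with $\lambda_f\circ\be=0$ form a closed subgroup. The quotient by it is torsion-free, and it is non-zero by Theorem~\ref{thm:multone}. So the subgroup is nowhere dense. There are countably many newforms, and by Baire's theorem we can choose $\be^\pm$ outside all these subgroups.

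The continuous $\lambda_f$-eigenfunctions of sign $\pm$ form the dual of the fibre of $\cM^\pm$ at $\lambda_f$. This has dimension one by Theorem~\ref{thm:multone}, which proves (1).

If $\epsilon(f)=\epsilon'(f)=1$, part (1) shows that $e_f$ is a non-zero multiple of the function of Proposition~\ref{prop:gross}. This proves (2). In the same way, the first assertion of (3) follows from Proposition~\ref{prop:heegner}.

Finally, let $f$ correspond to an elliptic curve $E/\Q$, with $\epsilon(f)=-1$ and $\epsilon'(f)=1$. We may take for $\omega$ the pull-back of an invariant differential under a modular parametrization. Let $P_d\in E(K)\otimes\Q$ be the image of $y_d$. The Gross--Zagier formula \cite[Theorem 1.2]{YZZ} involves the same local integrals as the proof of Proposition~\ref{prop:gross}. It gives
\[
\hat h(P_d)=C\sqrt{pd}\;L'(f,1)\,L(f,D,1),
\]
with $C\ne0$ independent of $d$. If all the $P_d$ vanish, both sides of the desired identity vanish. Otherwise, by Kolyvagin's theorem, $E(Q)\otimes\Q=\Q P$ for some $P$, where $Q=\Q$, and $E(K)\otimes\Q=\Q P$ whenever $P_d\neq0$. So $P_d=r_dP$ with $r_d\in\Q$. Then $\hat h(P_d)=r_d^2\,\hat h(P)$ and $c_d(f)=r_d\,\gamma_f\log_E(P)$. Since $\log_E(P)\neq0$, the identity follows.
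\end{proof}

If $\TT_\m$ is regular and some newform belongs to $\m$, then $\cM^\pm_\m$ is free of rank one, by Theorems~\ref{thm:finite} and~\ref{thm:multone}. In that case we can choose $\be^\pm$ to be an isomorphism at $\m$, so that all the $e_f$ belonging to $\m$ are primitive. The ring $\TT_\m$ is regular when its residual representation $\bar\rho$ is absolutely irreducible and $H^2(G_{\Q,Np},\ad^0\bar\rho)=0$, because its tangent space modulo $p$ then has dimension at most $2$.

\begin{corollary}\label{cor:nonvanishing}
Let $N=1$ and let $d$ be admissible. Assume one of the following.
\begin{enumerate}
\item[(a)] The ring $\TT_\m$ is regular, and the coefficient $c_d$ of \eqref{eq:PT} is a $p$-adic unit for some $p$-integral eigenvector of level $p^2$ belonging to $\m$.
\item[(b)] The ideal $\m$ is generated by $p$ and the $T_\ell-\ell-1$, and $p\nmid h_D$.
\end{enumerate}
Let $f$ be a newform of any weight $2k$ and any level $p^n$ belonging to $\m$. If $\epsilon(f)=\epsilon'(f)=1$, then $L(f,k)L(f,D,k)\ne0$. If $k=1$ and $\epsilon(f)\epsilon'(f)=-1$, then $L(f,s)L(f,D,s)$ has a simple zero at $s=1$.
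\end{corollary}

\begin{proof}
We first check that $\TT_\m$ is regular in case (b). Let $\bar\omega$ be the cyclotomic character modulo $p$, and put $h_i=\dim H^1(G_{\Q,p},\bar\omega^i)$. By \cite[Theorem 2]{Be}, the tangent space of $\TT_\m/p$ has dimension at most $h_0+h_1h_{-1}$. Class field theory and Kummer theory give $h_0=h_1=1$. The $\bar\omega^2$-part of the class group of $\Q(\mu_p)$ is trivial, by Herbrand's theorem for $B_2=1/6$ and reflection. So $h_{-1}=1$ by global duality. Since $\dim\TT_\m=3$, the ring is regular.

In both cases there is an eigenfunction $\cM^+_\m\to\overline\F_p$ which does not vanish on $z_d$; in case (b) it is the constant function. So $z_d$ generates the free module $\cM^+_\m$, and $\bc_d^+$ is a unit of $\TT_\m$ for our choice of $\be^+$. Thus $c_d(f)\ne0$. The first conclusion follows from Theorem~A(2). The second follows from Theorem~A(3) and the Gross--Zagier formula.
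\end{proof}

\appendix
\section{The Casimir operator}

The statements below are insensitive to a finite unramified extension of scalars. We replace $\Z_p$ by such an extension $\cO$, chosen so that every $\TT_\m$ has the same residue field $\F$ as $\cO$. The letter $H$ denotes either of the two groups of Section~\ref{sec:quat}.

\subsection{Symbols}
The elements $g_1=\exp\xi$, $g_2=\exp(j\xi)$ and $g_3=\exp(pj)$ are an ordered basis of $H$ for a $p$-valuation, with values $\frac12,\frac12,1$ \cite{La}. Put $b_i=g_i-1$, so that $t=b_1$. The elements of $\Lambda$ are the series $\sum c_\alpha b^\alpha$ in the ordered monomials $b^\alpha=b_1^{\alpha_1}b_2^{\alpha_2}b_3^{\alpha_3}$, with $c_\alpha\in\cO$. The locally analytic distributions on $H$ form the algebra $\cD$ of such series over $\cO[1/p]$ which converge on the open unit polydisc.

For rational $\sigma=(\sigma_1,\sigma_2)$ with $0<2\sigma_1<\sigma_2<4\sigma_1$ and $\sigma_2<1$, put
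\[
v_\sigma\Bigl(\sum c_\alpha b^\alpha\Bigr)=\min_\alpha\bigl(v_p(c_\alpha)+\sigma_1(\alpha_1+\alpha_2)+\sigma_2\alpha_3\bigr).
\]
A number $\tau\le1/4$ will stand for the pair $(\tau,5\tau/2)$. We set $\deg b^\alpha=\alpha_1+\alpha_2+\frac52\alpha_3$ and $\Fil^c\Lambda=\{4v_{1/4}\ge c\}$. The \emph{symbol} of an element is its leading term in the associated graded ring, and $P$ is the symbol of $p$.

\begin{lemma}\label{lem:graded}
The function $v_\sigma$ is a valuation on $\cD$. Its graded ring is the commutative ring $\F[P^{\pm1},b_1,b_2,b_3]$.
\end{lemma}

\begin{proof}
Write $g_lg_i$, for $i<l$, as an ordered product of powers of $g_1,g_2,g_3$. Its exponents are congruent modulo $p$ to those of $g_ig_l$, except for the exponent of $g_3$ in $g_2g_1$. Hence
\begin{gather*}
v_\sigma(b_2b_1-b_1b_2)\ge\min(\sigma_2,\,p\sigma_1,\,1+\sigma_1)>2\sigma_1,\\
v_\sigma(b_3b_i-b_ib_3)\ge\min(p\sigma_1,\,1+\sigma_1)>\sigma_1+\sigma_2\qquad(i=1,2).
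\end{gather*}
So reordering a word in the $b_i$ changes it by words of greater weight. The weights are discrete, and words of large weight tend to zero. It follows that $v_\sigma(b^\alpha b^{\alpha'}-b^{\alpha+\alpha'})>v_\sigma(b^{\alpha+\alpha'})$, which proves the lemma.
\end{proof}

The Casimir element
\[
\Omega=\frac{(\log g_1)^2}{\delta}-\frac{(\log g_2)^2}{u\delta}+\frac{(\log g_3)^2}{p^2u}
\]
is central in $\cD$, and acts on $V_k$ by $(2k-1)^2-1$. Put $\kappa(r)=\min_{m\ge0}(p^mr-m)$. This function is continuous and strictly increasing, and $\kappa(r/p)=\kappa(r)-1$ for $r\le1$. We have
\[
v_\sigma(\Omega)\ge\beta(\sigma):=\min\bigl(2\kappa(\sigma_1)-1,\ 2\kappa(\sigma_2)-2\bigr).
\]
If $b$ has weight $\theta p^{-m}$ with $\frac1{p-1}<\theta<\frac p{p-1}$, the only dominant term of $\log(1+b)$ is $b^{p^m}/p^m$. So, up to a unit and a power of $P$, the symbol of $\Omega$ for $v_\tau$ is
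\begin{equation}\label{eq:symbols}
b_2^{2p^m}-ub_1^{2p^m}\quad\text{if }\tau=\tfrac25p^{-m},\qquad\qquad
b_3^{2p^m}\quad\text{if }\tau=\tfrac3{10}p^{-m},
\end{equation}
and $v_\tau(\Omega)=\beta(\tau)$ in both cases.

Fix a maximal ideal $\m$ of $\TT$ and a surjection $\cO[[x_1,\dots,x_n]]\to\TT_\m$. Let $L$ be $M_\m$ or $M'_\m$. It is a submodule of some $\Lambda^a$, with $p$-torsion-free quotient. For $M'_\m$ this follows from \eqref{eq:complex}. The module $M_\m$ is projective, hence free, and we take $M_\m=\Lambda^a$. If $\m_\Lambda$ is the maximal ideal of $\Lambda$, then $L/\m_\Lambda L$ is finite. So there is $C$ such that
\begin{equation}\label{eq:nilpotent}
\m^{Ci}L\subset\m_\Lambda^iL\qquad\text{for all }i\ge0.
\end{equation}

The next proposition follows the method of \cite{DPS1}.

\begin{proposition}\label{prop:casimir}
There is a series $s\in\cO[1/p][[x_1,\dots,x_n]]$, convergent on the open unit polydisc and the same for both choices of $L$, whose truncations $s_i$ satisfy $s_iy\to\Omega y$ in $\cD^a$ for all $y\in L$.
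\end{proposition}

\begin{proof}
The square of the difference of the two Hodge--Tate--Sen weights is a rigid analytic function on the generic fibre of $\TT_\m$. This is Sen's theorem \cite{Sen}, extended to pseudocharacters in \cite{PQ}. Subtract $1$ and lift the result to a function $s$ on the polydisc. At a classical point of weight $2k$ its value is $(2k-1)^2-1$.

By \eqref{eq:nilpotent}, the sequence $s_iy$ converges for every $v_\sigma$. Let $\phi$ be an $a$-tuple of functions on $H$ which are locally matrix coefficients of $V_k$. The functional that $\phi$ defines on $L$ is a finite sum of eigenvectors for classical points of weight $2k$. So $\lim s_iy$ and $\Omega y$ take the same value on $\phi$. Such functions span a dense subspace of the locally analytic functions.
\end{proof}

\subsection{Finiteness}
Let $R=\Lambda[[x_1,\dots,x_n]]$. Extend $v_\tau$ to a valuation $v_{\varepsilon,\tau}$ on $R[1/p]$ by giving the $x_i$ a rational weight $\varepsilon>0$. The \emph{initial form} of a non-zero element of $(R/p)^g$ is the sum of its terms $x^\gamma b^\alpha$ for which $(|\gamma|,\deg b^\alpha)$ is lexicographically least. Initial forms multiply as in the polynomial ring $\F[x,b]$.

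\begin{lemma}\label{lem:standard}
Let $\cK\subset R^g$ be a submodule with $p$-torsion-free quotient, where $n=0$ is allowed. Let $\ini(\cK)\subset\F[x,b]^g$ be the module of initial forms of $\cK/p\cK$. There are generators $k_1,\dots,k_r$ of $\cK$ with the following property, for $\varepsilon$ small and $\tau$ small in terms of $\varepsilon$. Every $k\in\cK[1/p]$ has its symbol in $\ini(\cK)[P^{\pm1}]$, and can be written as $\sum\rho_ik_i$ with $v_{\varepsilon,\tau}(\rho_ik_i)\ge v_{\varepsilon,\tau}(k)$.
\end{lemma}

\begin{proof}
Choose $k_i$ whose reductions have initial forms generating $\ini(\cK)$, say of bidegrees $(d_i,d_i')$. If $\varepsilon d_i<1/2$ and $\tau d_i'<\min(\varepsilon,1/2)$, then the symbol of $k_i$ is this initial form. Choose multiples $x^\gamma b^\alpha k_i$ whose initial forms are an $\F$-basis of $\ini(\cK)$. Every element of $\cK$ is a convergent $\cO$-linear combination of them. This is seen by successive approximation, first in $\deg b^\alpha$, then in $|\gamma|$, and then in powers of $p$; the last step uses $\cK\cap pR^g=p\cK$. The symbols of these multiples are linearly independent over $\F[P]$, so no cancellation occurs in such a combination. Both assertions follow.
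\end{proof}

Call a finitely generated $\Lambda/p$-module $Q$ \emph{small} if $\gr Q$, for a good filtration, is supported on $\{b_3=0,\ b_2^2=ub_1^2\}$. This property is stable under subquotients and extensions. If $Q$ is small, then $\gr Q$ is finite over $\F[b_1]$, so $Q$ is finite over $\F[[t]]$.

\begin{proposition}\label{prop:small}
The module $L/\m L$ is small.
\end{proposition}

\begin{proof}
Choose generators $y_1,\dots,y_g$ of $L\subset\Lambda^a$ as in Lemma~\ref{lem:standard}; for $L=M_\m$ we take a basis. Write $L=R^g/\cK$, with the basis vector $e_l$ mapping to $y_l$, and fix $\varepsilon$ as in the lemma for $\cK$. Let $\Omega_i\in\Lambda[1/p]$ be the truncations of $\Omega$. By Proposition~\ref{prop:casimir} and the lemma, for small $\tau$ we have $(s_i-\Omega_i)y_l=\sum_{l'}\rho_{i,l'}y_{l'}$, with $\rho_{i,l'}\in\Lambda[1/p]$ tending to zero for $v_\tau$. Thus
\[
(s_i-\Omega_i)e_l-\sum_{l'}\rho_{i,l'}e_{l'}\in\cK[1/p].
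\]
The numbers $v_{\varepsilon,\tau}(s_i)$ are bounded below independently of $i$ and $\tau$, whereas $\beta(\tau)\to-\infty$ as $\tau\to0$. Take $\tau$ as in \eqref{eq:symbols} with $m$ large, and then $i$ large. The displayed element has the symbol of $-\Omega e_l$. So $\ini(\cK)$ contains
\begin{equation}\label{eq:relations}
(b_2^{2p^m}-ub_1^{2p^m})\,e_l\qquad\text{and}\qquad b_3^{2p^m}e_l .
\end{equation}
These do not involve $x$. Setting $x=0$, we see that they are initial forms of elements of the kernel of $(\Lambda/p)^g\to L/\m L$.
\end{proof}

\begin{lemma}\label{lem:small}
Let $Q$ be small.
\begin{enumerate}
\item The rank of $Q$ over $\F[[t]]$ is at most $\liminf p^{-m}\dim Q_{H^{p^m}}$.
\item The elements of $Q$ killed by a power of $t$ form a finite $\Lambda$-submodule.
\item We have $\Ext^i_{\Lambda/p}(Q,\Lambda/p)=0$ for $i\le1$, and also for $i=2$ if $Q$ is finite.
\end{enumerate}
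\end{lemma}

\begin{proof}
Since $\gr Q$ is finite over $\F[b_1]$, there is $C$ with $\Fil^{i+C}Q\subset t^iQ$ for all $i$. For $g\in H^{p^m}$, the element $g-1$ has order at least $p^m$ in $\Lambda/p$. This gives (1).

Multiplication by $b_1$ is injective on $\gr Q$ in large degrees. So if $y$ is not $t$-torsion, then $t^iy$ has order $i+O(1)$. Now suppose that $t^{p^m}y=0$, and let $g\in H$. The commutator $c$ of $g_1^{p^m}$ and $g$ has $p$-valuation at least $m+1$, so $c-1$ has order at least $\frac52p^m$ in $\Lambda/p$. Hence
\[
t^{p^m}gy=g\bigl(g^{-1}g_1^{p^m}g-g_1^{p^m}\bigr)y
\]
has order at least $\frac52p^m-O(1)$. Letting $m$ grow, we conclude that $gy$ is torsion. This gives (2).

Finally, $\gr\Ext^i(Q,\Lambda/p)$ is a subquotient of $\Ext^i_{\F[b]}(\gr Q,\F[b])$. This vanishes for $i<3-\dim\gr Q$, which gives (3).
\end{proof}

\begin{theorem}\label{thm:finite}
The $\TT$-modules $\cM$ and $\cM'$ are finitely generated, $\TT$ has pure dimension $3$, and $\cM$ is maximal Cohen--Macaulay.
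\end{theorem}

\begin{proof}
Give $L$ the filtration coming from $\Lambda^g$. The graded module of the kernel of $\Lambda^g\to L/\m L$ contains the $Pe_l$ and the elements \eqref{eq:relations}. Modulo $b_1$, these generate everything of large degree. Hence, enlarging $C$, we have $\Fil^cL\subset tL+\m\Fil^{c-C}L+\Fil^{c+1/2}L$ for $c\ge C$. By compactness the last term can be dropped. Together with \eqref{eq:nilpotent}, this gives
\begin{equation}\label{eq:equivalent}
\Fil^{Ci}(L/tL)\subset\m^i(L/tL),\qquad\m^{Ci}(L/tL)\subset\Fil^i(L/tL).
\end{equation}
By Nakayama's lemma, $L/tL$ is finitely generated over $\TT_\m$, and $L$ is finitely generated over $\TT_\m[[t]]$. The length of $\cM_\m/\Fil^i$ grows like $i^3$, so $\cM_\m$ has dimension $3$. It is faithful by Lemma~\ref{lem:density}, so $\dim\TT_\m=3$.

Let $(p,y,z)$ be a system of parameters of $\TT_\m$. Consider the Koszul complex of $(y,z)$ on the free $\Lambda/p$-module $M_\m/p$. Its homology modules are killed by a power of $\m$. By the Artin--Rees lemma over $\TT_\m[[t]]$, they are subquotients of $(M_\m/(p,\m^i))^2$ for some $i$, so they are small. Now $H_2$ lies in a free module, so it vanishes by Lemma~\ref{lem:small}(3). Then $H_1$ lies in a module of projective dimension at most $1$, so it vanishes too.

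Thus $Q=M_\m/(p,y,z)$ has projective dimension at most $2$. By Lemma~\ref{lem:small}(3) it has no non-zero finite submodule, and by Lemma~\ref{lem:small}(2) it has no $t$-torsion. So $(p,y,z,t)$ is a regular sequence on $M_\m$, and hence so is $(t,p,y,z)$. This means that $\cM_\m$ is maximal Cohen--Macaulay. Since it is faithful, $\TT_\m$ has pure dimension.
\end{proof}

\subsection{Comparison with modular curves}
The module $\Lambda/t\Lambda$ has the monomials $b_2^ib_3^l$ as a topological basis. This defines $v_\sigma$ on it, and on $\cD/t\cD$, where $\Omega$ acts. We have $\cM=(\Lambda/t\Lambda)^h$, with a basis adapted to the decomposition into the $\cM_\m$. By \eqref{eq:complex}, $\cM'$ embeds in $(\Lambda/t\Lambda)^{a_1}$.

The next lemma is an analogue of elliptic regularity. Each symbol in \eqref{eq:symbols} gives a gain in one variable, and convexity combines the two gains.

\begin{lemma}\label{lem:regularity}
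Let $\Phi:\cM_\m\to\cM'_\m$ be $\TT$-linear, and let $0<\alpha<1$. There are $\tau$ and $C$ such that $v_\tau(\Phi y)\ge\alpha\tau\deg y-C$ for every monomial $y=b_2^ib_3^le$, where $e$ is a basis vector.
\end{lemma}

\begin{proof}
Call a pair $(\alpha_1,\alpha_2)$ \emph{good} if, for some $\tau$ and $C$ and all monomials,
\[
v_\tau\bigl(\Phi(b_2^ib_3^le)\bigr)\ge\tau\bigl(\alpha_1i+\tfrac52\alpha_2l\bigr)-C .
\]
On elements with integral coefficients, $v_{\tau'}\ge(\tau'/\tau)v_\tau$ for $\tau'\le\tau$. So such an inequality persists for all smaller $\tau$, and the good pairs form a convex set. By \eqref{eq:equivalent} and \eqref{eq:nilpotent}, the pair $(\alpha_0,\alpha_0)$ is good for some rational $\alpha_0>0$.

We will find $\eta>0$, depending only on $\alpha$, with this property: if $(\alpha_0,\alpha_0)$ is good and $\alpha_0\le\alpha$, then $((1+\eta)\alpha_0,\alpha_0)$ and $(\alpha_0,(1+\eta)\alpha_0)$ are good. By convexity we can then replace $\alpha_0$ by $(1+\eta/2)\alpha_0$, and the lemma follows by iteration.

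For $m$ large, put
\[
\sigma=(\tfrac25p^{-m},\,p^{-m}),\qquad\sigma'=((1+\eta)\sigma_1,\,\sigma_2),\qquad\tau=\sigma_1/\alpha_0 .
\]
By the properties of $\kappa$, we can choose a rational $\eta>0$, independent of $m$ and $\alpha_0$, such that $\Omega$ has the same symbol for $\sigma$ and $\sigma'$, and $\beta(\sigma)\le\beta(\sigma')<\beta(\tau)$. By hypothesis $v_\tau(\Phi y)\ge v_\sigma(y)-C$, so $\Phi$ extends to the completions. Since $\Phi$ commutes with the $s_i$, Proposition~\ref{prop:casimir} gives $\Phi(\Omega y)=\Omega\Phi(y)$.

Let $y=b_2^ib_3^le$ with $i\ge2p^m$, and put $y'=b_2^{i-2p^m}b_3^le$. By \eqref{eq:symbols} and Lemma~\ref{lem:graded} we can write, modulo $t\cD$,
\[
y=\gamma\,\Omega y'+y'',
\]
where $\gamma$ is a constant and, for $*\in\{\sigma,\sigma'\}$,
\[
v_*(\gamma y')+\beta(*)=v_*(y),\qquad v_*(y'')\ge v_*(y)+\varepsilon .
\]
The number $\varepsilon>0$ is independent of $y$, because the valuations are discrete. We may assume that $\beta(\tau)\ge\beta(\sigma')+\varepsilon$.

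We claim that, after enlarging $C$, for all $r\ge0$ and all monomials $y$,
\[
v_\tau(\Phi y)\ge\min\bigl(v_{\sigma'}(y),\ v_\sigma(y)+r\varepsilon\bigr)-C .
\]
This holds for $r=0$. It holds for all $r$ when $i<2p^m$, because $v_{\sigma'}-v_\sigma$ is bounded on those monomials. For $i\ge2p^m$ we have $\Phi y=\gamma\,\Omega\,\Phi y'+\Phi y''$. Apply the claim for $r$ to $y'$ and to the monomials of $y''$, and use $v_\tau(\Omega)\ge\beta(\tau)$. This gives the claim for $r+1$.

Letting $r\to\infty$ we get $v_\tau(\Phi y)\ge v_{\sigma'}(y)-C$, so $((1+\eta)\alpha_0,\alpha_0)$ is good. The other pair is treated in the same way, with $\sigma=(\frac3{10}p^{-m},\frac34p^{-m})$, with $\sigma'=(\sigma_1,(1+\eta)\sigma_2)$, and with $b_3$ in the role of $b_2$.
\end{proof}

\begin{theorem}\label{thm:compare}
If $2\rk_\fq\cM\ge\rk_\fq\cM'$ for all minimal primes $\fq$ of $\TT$, then equality holds for all $\fq$.
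\end{theorem}

\begin{proof}
Suppose that the inequality is strict at $\fq$. Since $\TT$ is reduced, there is a $\TT$-linear map
\[
\Psi:\cM^2\to\cM'\oplus\TT/\fq
\]
whose cokernel $Z$ has dimension at most $2$. Let $\fr$ be the Jacobson radical of $\TT$, and let $C\ge1$ be an integer satisfying \eqref{eq:equivalent} for all $\m$. Fix $\alpha<1$ and $r\ge1$, and let $c$ be a large multiple of $C$. Define
\begin{align*}
A_1&=\cM^2/(p^r,\Fil^c),\\
A_2&=\text{the image of $\cM'$ in }(\Lambda/t\Lambda)^{a_1}/(p^r,\Fil^{\alpha c}),\\
A_3&=\TT/(\fq,p^r,\fr^{c/C}).
\end{align*}
By \eqref{eq:equivalent} and Lemma~\ref{lem:regularity}, applied with a slightly larger $\alpha$, the map $\Psi$ induces a map $A_1\to A_2\oplus A_3$. Its cokernel is a quotient of $A_4=Z/(p^r,\fr^{Cc})Z$. We estimate the lengths over $\cO$ of these four modules, up to errors $O(c)$ which may depend on $r$ and $\alpha$.

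There are $c^2/5+O(c)$ monomials $b_2^ib_3^l$ of degree less than $c$. So $A_1$ has length $2hrc^2/5$.

Let $J$ be the image of $\partial$ in \eqref{eq:complex}. It contains $I^{\oplus a_0}$, where $I$ is the augmentation ideal of $\Lambda$. Every monomial other than $1$ is a left multiple of some $b_i$, so $\partial(\Fil^{\alpha c})$ contains $I^{\oplus a_0}\cap\Fil^{\alpha c+3}$. Hence the cokernel of the inclusion defining $A_2$, which is $J/(tJ+p^rJ+\partial\Fil^{\alpha c})$, has length at most $a_0r\alpha^2c^2/5$. Since $a_1-a_0=2h$, the length of $A_2$ is at least $2hr\alpha^2c^2/5$.

The ring $\TT/\fq$ has dimension $3$ and no $p$-torsion. By the additivity of multiplicities, $A_3$ has length $e_3rc^2$, with $e_3>0$ independent of $r$.

The module $Z/(Z[p^\infty]+p^rZ)$ has dimension at most $1$, and $Z[p^\infty]$ has dimension at most $2$. So $A_4$ has length at most $e_4c^2$, with $e_4$ independent of $r$.

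Dividing by $c^2$ and letting $c\to\infty$, we obtain
\[
\tfrac25hr\alpha^2+e_3r\le\tfrac25hr+e_4 .
\]
Letting $\alpha\to1$ gives $e_3r\le e_4$ for all $r$, a contradiction.
\end{proof}

\end{document}
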